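\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\set}[2]{\left\{ #1 \ : \ #2 \right\}}

\title{The exponent in the multidimensional \\ van der Corput lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Carbery, Christ, and Wright \cite{ccw} proved that the single inequality $\partial^\beta u \geq 1$ on the unit cube in $\R^n$ implies a uniform power bound for the sublevel sets of $u$. Their exponent is exponentially small in $n$, and it has been an open problem whether it can be raised to the natural value $1/|\beta|$. We show that it cannot, and that the exponential loss is necessary: for $\beta = (1,\ldots,1)$ the best exponent is less than $1/n$ for every $n \geq 4$, and it equals $2^{-n}$ up to a factor polynomial in $n$. As a corollary we find, to the same accuracy, the best uniform decay rate of scalar oscillatory integrals when $\beta = (2,1,\ldots,1)$.
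\end{abstract}

Let $u$ be a smooth, real-valued function on $Q := [0,1]^n$, and suppose that
\begin{equation} \partial^\beta u \geq 1 \mbox{ on } Q \label{hyp} \end{equation}
for some nonzero multiindex $\beta$. The most basic questions about uniformity in the theory of scalar oscillatory integrals concern the inequalities
\begin{align}
\left| \set{x \in Q}{|u(x)| \leq \epsilon} \right| & \leq C \epsilon^{\delta}, \label{sub} \\
\left| \int_Q e^{i \lambda u(x)} dx \right| & \leq C |\lambda|^{-\gamma}, \label{osc}
\end{align}
in which $C$ must be independent of $\epsilon > 0$, of $\lambda \neq 0$, and of the phase $u$. We write $\delta_\beta$ and $\gamma_\beta$ for the suprema of the exponents for which \eqref{hyp} implies \eqref{sub} and \eqref{osc}, respectively, and we abbreviate $\delta_{(1,\ldots,1)}$ to $\delta_n$. In one dimension, van der Corput's lemma and its sublevel set analogue say that both exponents equal $1/|\beta|$ (provided $|\beta| \geq 2$ in the case of \eqref{osc}). One would like to know what becomes of this statement in several variables.

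When something more is known about the phase, sharp estimates are available in all dimensions. The exponent $1/|\beta|$ is correct for polynomials of bounded degree and, more generally, for Pfaffian functions of bounded format; see Carbery, Christ, and Wright \cite{ccw}; Carbery and Wright \cite{cw}; Phong, Stein, and Sturm \cite{pss}; and Gressman \cite{g1}. Bruna, Nagel, and Wainger \cite{bnw} estimated oscillatory integrals with convex phases of finite type by volumes of caps. Gressman \cite{g2} removed the convexity, under hypotheses which control high derivatives of the phase by lower ones on a suitable family of balls. As he points out there, uniformity in this subject is often bought at the expense of sharpness. Our purpose is to determine the price when there is no control of the phase at all beyond \eqref{hyp}.

The fundamental theorem in this generality is due to Carbery, Christ, and Wright \cite{ccw}: $\delta_\beta$ is always positive, and so is $\gamma_\beta$ when some entry of $\beta$ is at least two. Their argument loses a constant factor in the exponent with each new variable. For $\beta = (1,\ldots,1)$ it leaves the range
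\[ 2^{1-n} \leq \delta_n \leq \frac{1}{n}, \]
which determines $\delta_n$ only for $n \leq 2$. Whether $\delta_\beta = 1/|\beta|$ has remained open (see, for example, the discussion by Steinerberger \cite{st}). The problem is tied in \cite{ccw} to combinatorics, since a sublevel set cannot contain all the vertices of an axis-parallel box of large volume. Very dense sets without boxes are known from work on the box problem of Erd\H{o}s \cite{er}; see Katz, Krop, and Maggioni \cite{kkm} and Conlon, Pohoata, and Zakharov \cite{cpz}. Such sets limit what can be proved using boxes alone, but they do not bound $\delta_n$, because a sublevel set obeys many other constraints. (Already in the plane, it cannot contain the six corners of a large L-shaped region.) We construct actual phases, and they show that the lower end of the range is essentially the truth.

\begin{theorem} \label{maintheorem}
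For every $n \geq 2$,
\[ 2^{1-n} \leq \delta_n \leq 6 n^{5/2} 2^{-n}. \]
More precisely, let $\theta := 6 n^{5/2} 2^{-n}$. There are positive constants $c$ and $C$, depending only on $n$, such that for each $\epsilon \in (0,1)$ some smooth $u$ satisfies
\begin{equation} 1 \leq \partial_1 \cdots \partial_n u \leq C \mbox{ on } Q \quad \mbox{and} \quad \left| \set{x \in Q}{|u(x)| \leq \epsilon} \right| \geq c \epsilon^{\theta}. \label{example} \end{equation}
\end{theorem}

The lower bound for $\delta_n$ is the one just quoted; what is new is \eqref{example}. Note that the examples persist even if the mixed derivative is also assumed bounded above by a sufficiently large constant. The bound of theorem \ref{maintheorem} improves on $1/n$ only when $n$ is fairly large, but a variant of the construction does so already in four variables.

\begin{theorem} \label{lowdim}
For every $n \geq 2$, the conclusion \eqref{example} also holds with $\theta := \frac{2}{3(n-1)}$. In particular, $\delta_n < 1/n$ for all $n \geq 4$.
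\end{theorem}

Our third result applies to arbitrary multiindices, and to phases for which \eqref{hyp} is an equality. Call a function on $Q$ \emph{degenerate} when it is a finite sum of smooth, real-valued functions, each independent of at least one of the variables. Degenerate functions are annihilated by $\partial^\beta$ whenever all entries of $\beta$ are positive.

\begin{theorem} \label{exact}
Suppose that $n \geq 6$ and that all $n$ entries of $\beta$ are positive, and let $\theta := 3 n^{5/4} 2^{-\sqrt{n}}$. There is a $c > 0$, depending only on $\beta$, such that for each $\epsilon \in (0,1)$ some degenerate $h$ satisfies
\[ \left| \set{x \in Q}{|x^\beta + h(x)| \leq \epsilon} \right| \geq c \epsilon^{\theta}. \]
Thus \eqref{sub} fails for every $\delta > \theta$, even among phases with $\partial^\beta u \equiv 1$.
\end{theorem}

These theorems have the following consequences for oscillatory integrals. The last one concerns a multilinear form of the kind studied by Christ, Li, Tao, and Thiele \cite{cltt}.

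\begin{corollary} \label{osccor}
If $\beta = (2,1,\ldots,1)$ has $n \geq 3$ entries, then
\[ 2^{-n} \leq \gamma_\beta \leq 12 n^{5/2} 2^{-n}. \]
If $\beta$ is any multiindex with $n \geq 6$ entries, all positive, then $\gamma_\beta \leq 3 n^{5/4} 2^{-\sqrt n}$. Finally, if $n \geq 6$, $0 < \gamma < 1$, and
\begin{equation} \left| \int_Q e^{i \lambda x_1 \cdots x_n} \prod_{j=1}^n F_j(x) \, dx \right| \leq C |\lambda|^{-\gamma} \prod_{j=1}^n \|F_j\|_\infty \label{multi} \end{equation}
for all $\lambda \neq 0$ and all bounded functions $F_j$ independent of $x_j$, then $\gamma \leq 3 n^{5/4} 2^{-\sqrt n}$.
\end{corollary}

Informally, the construction runs as follows. Expand each variable in a large base $A$, so that $x_1 \cdots x_n$ becomes, to accuracy $A^{-R}$, a sum of products of digits. To each set $S$ consisting of half of the variables, attach a polynomial $B_S$ in the digits of those variables which takes only $A^{O(n)}$ values. The single equation $\sum_S B_S = \mathrm{const}$ then holds on a set of measure $A^{-O(n)}$. On that set every $B_S$, multiplied by any function of the remaining variables, agrees with a degenerate function. Since there are nearly $2^n$ sets $S$, these products can account for all of the terms in the expansion even when $R$ is nearly $2^n$. Some terms are accounted for many times, so what we obtain is not $x_1 \cdots x_n$. The key observation is that this does not matter: once the digits are suitably weighted, the mixed derivative is positive regardless of the multiplicities.

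Two ingredients have precedents. That one equation can impose exponentially many conditions is the principle behind the multilinear constructions for the box problem \cite{kkm,cpz}. Announcing a single sum, from which each of several parties subtracts the terms it already knows, is a familiar device in multiparty communication complexity. In that subject Grolmusz \cite{gr} showed, by a different method, that a similar loss of $2^{-n}$ from repeated use of the Cauchy-Schwarz inequality is necessary.

The paper has three sections. Section \ref{initial} collects elementary facts about the exponents and then introduces smooth digits, together with the positivity lemma just described. Section \ref{theproof} proves a covering lemma for multiindices and deduces theorem \ref{maintheorem}. Section \ref{therest} treats theorem \ref{lowdim}, theorem \ref{exact}, and corollary \ref{osccor} in turn, and ends with the cases which remain open. The notation $X \lesssim Y$, or $X = O(Y)$, always refers to a constant depending only on $n$ and $\beta$. The number of digits $R$ will be determined by $n$, so constants may depend on $R$, but they never depend on the base $A$.

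\section{Initial steps} \label{initial}

\subsection{Basic observations}

Both exponents are unchanged when the entries of $\beta$ are permuted. Since the left-hand sides of \eqref{sub} and \eqref{osc} are at most one, either inequality remains true when its exponent is replaced by a smaller positive one. The phase $(x_1 + \cdots + x_n - n/2)^{|\beta|}/|\beta|!$ shows that $\delta_\beta \leq 1/|\beta|$. Passing from $u(x)$ to $u(x) z^k / k!$, where $z \in [0,1]$ is a new variable, shows that
\begin{equation} \delta_{(\beta,k)} \leq \delta_\beta. \label{monotone} \end{equation}
For completeness we recall the differencing argument, going back to \cite{ccw}, which gives our lower bounds.

\begin{proposition} \label{lower}
We have $\delta_n \geq 2^{1-n}$. If $\beta = (2,1,\ldots,1)$ has $n$ entries, then $\gamma_\beta \geq 2^{-n}$.
\end{proposition}
\begin{proof}
When $n=1$ these are the mean value theorem and van der Corput's lemma. It therefore suffices to show that if \eqref{sub} or \eqref{osc} holds for some $\beta$ with an exponent less than one, then it holds for $(\beta,1)$ with half of that exponent. Suppose $\partial_x^\beta \partial_s u(x,s) \geq 1$. For $s \neq t$, the function $v_{s,t}(x) := (u(x,s) - u(x,t))/(s-t)$ satisfies \eqref{hyp}. Let $E$ be the set where $|u| \leq \epsilon$ and let $E_s$ be its slice at height $s$. Then $|v_{s,t}| \leq 2\epsilon/|s-t|$ on $E_s \cap E_t$, and Cauchy-Schwarz in $x$ gives
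\[ |E|^2 \leq \int_0^1 \! \int_0^1 |E_s \cap E_t| \, ds \, dt \leq C \int_0^1 \! \int_0^1 \left( \frac{2 \epsilon}{|s-t|} \right)^{\delta} ds \, dt. \]
In the same way,
\begin{align*}
\left| \iint e^{i \lambda u} \, dx \, ds \right|^2 & \leq \int_0^1 \! \int_0^1 \left| \int e^{i \lambda (s-t) v_{s,t}} dx \right| ds \, dt \\
& \leq C \int_0^1 \! \int_0^1 |\lambda (s-t)|^{-\gamma} ds \, dt.
\end{align*}
Both double integrals converge.
\end{proof}

All of our sublevel sets come from the next lemma. For $S \subseteq \{1,\ldots,n\}$, let $x_S$ denote the variables $x_i$ with $i \in S$, and let $S^c$ be the complement of $S$.

\begin{lemma} \label{oneeq}
Let $\mathcal S$ be a family of nonempty subsets of $\{1,\ldots,n\}$. For each $S \in \mathcal S$, let $B_S$ be a smooth real function of $x_S$ and $G_S$ a smooth real function of $x_{S^c}$. Suppose that $\sum_S |B_S| \leq D$ on $Q$ and that, for some $L \geq 1$, every $B_S$ takes values in $L^{-1} \Z$ on a measurable set $X \subseteq Q$. Then there is a degenerate function $h$ such that
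\begin{equation} h + \sum_{\substack{S,T \in \mathcal S \\ T \subseteq S}} B_S G_T \label{vanish} \end{equation}
vanishes on a subset of $Q$ of measure at least $|X|/(2DL+1)$.
\end{lemma}
\begin{proof}
The function $P := \sum_S B_S$ takes at most $2DL+1$ values on $X$, so it equals some constant $b$ on a set of the stated measure. Let
\[ h := \sum_{T \not\subseteq S} B_S G_T - b \sum_T G_T. \]
If $i \in T \setminus S$, then neither $B_S$ nor $G_T$ depends on $x_i$. Each $G_T$ also omits a variable, because $T$ is nonempty. Hence $h$ is degenerate. The function \eqref{vanish} equals $(P-b) \sum_T G_T$.
\end{proof}

When all members of $\mathcal S$ have the same cardinality, the sum in \eqref{vanish} is simply $\sum_S B_S G_S$.

\subsection{An aside on smooth digits} \label{digitsec}

Fix an integer $R \geq 1$. Choose a smooth, nondecreasing function $\sigma$ on $\R$ which vanishes on $[0, 1 - \frac{1}{2R}]$ and satisfies $\sigma(t+1) = \sigma(t) + 1$; an antiderivative of a suitable periodic bump function will do. This is a smoothed version of the integer part, and $|\sigma(t) - t| \leq 1$. For any integer $A \geq 2$, define
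\[ \sigma_0(t) := 0, \qquad \sigma_j(t) := A^{-j} \sigma(A^j t) \ \ (1 \leq j \leq R), \qquad \sigma_{R+1}(t) := t. \]
On $[0,1]$ we have, for all $j = 0,\ldots,R+1$,
\begin{equation} 0 \leq \sigma_j \leq 1, \qquad 0 \leq \sigma_j' \lesssim 1, \qquad |\sigma_j(t) - t| \leq A^{-j}. \label{stairs} \end{equation}
The \emph{digits} are the functions $\phi_j := \sigma_{j+1} - \sigma_j$ for $j = 0,\ldots,R$. They satisfy $\sum_j \phi_j(t) = t$ and $|\phi_j| \leq 2 A^{-j}$ on $[0,1]$.

Let $K$ be the set of $t \in [0,1]$ such that the fractional part of $A^j t$ is at most $1 - \frac{1}{2R}$ for each $j = 1,\ldots,R$. Each of these $R$ conditions excludes a set of measure $\frac{1}{2R}$, so $|K| \geq \frac12$. On $K$, the function $\sigma_j$ takes values in $A^{-j} \Z$ for $j \leq R$, and therefore $\phi_j$ takes values in $A^{-j-1} \Z$ for $j < R$.

Write $J := \{0,\ldots,R\}$. For $S \subseteq \{1,\ldots,n\}$ and $\alpha \in J^S$, let
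\[ |\alpha| := \sum_{i \in S} \alpha_i \quad \mbox{and} \quad \Phi_\alpha(x) := \prod_{i \in S} \phi_{\alpha_i}(x_i). \]
The remarks above give
\begin{align}
|\Phi_\alpha| & \lesssim A^{-|\alpha|} \mbox{ on } Q, \label{size} \\
\Phi_\alpha & \in A^{-|\alpha| - \# S} \Z \mbox{ on } K^n, \mbox{ provided every } \alpha_i < R. \label{lattice}
\end{align}
We will weight the digits by powers of the constant
\[ \tau := 2^{-2n-1}, \]
and we set $g := \sum_{j=0}^R \tau^j \phi_j$, so that
\begin{equation} \prod_{i \in S} g(x_i) = \sum_{\alpha \in J^S} \tau^{|\alpha|} \Phi_\alpha(x). \label{gprod} \end{equation}
The derivatives of the digits generally change sign. Nevertheless, a weighted sum in which every product of digits occurs has a positive mixed derivative.

\begin{lemma} \label{positive}
Suppose $1 \leq N(\alpha) \leq 2^n$ for every $\alpha \in J^n$, and let
\[ v := \sum_{\alpha \in J^n} N(\alpha) \tau^{|\alpha|} \Phi_\alpha. \]
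Then $\tau^{nR} \leq \partial_1 \cdots \partial_n v \lesssim 1$ on $Q$.
\end{lemma}
\begin{proof}
Let $W(\alpha) := N(\alpha) \tau^{|\alpha|}$ for $\alpha \in J^n$, and let $W(\alpha) := 0$ when some entry of $\alpha$ equals $R+1$. Because $\sigma_0 = 0$, summation by parts in each index gives
\[ v = \sum_{\alpha \in J^n} w(\alpha) \prod_{i=1}^n \sigma_{\alpha_i + 1}(x_i), \quad \mbox{where } w(\alpha) := \sum_{e \in \{0,1\}^n} (-1)^{|e|} W(\alpha + e). \]
In the sum defining $w(\alpha)$, the term $e = 0$ is at least $\tau^{|\alpha|}$, and each of the others has magnitude at most $2^n \tau^{|\alpha|+1}$. Thus $w(\alpha) \geq (1 - 2^{2n} \tau) \tau^{|\alpha|} > 0$. By \eqref{stairs}, every term of
\[ \partial_1 \cdots \partial_n v = \sum_{\alpha \in J^n} w(\alpha) \prod_{i=1}^n \sigma'_{\alpha_i + 1}(x_i) \]
is nonnegative and $O(1)$. Since $\sigma_{R+1}' = 1$, the term $\alpha = (R,\ldots,R)$ is the constant $W(R,\ldots,R)$, which is at least $\tau^{nR}$.
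\end{proof}

\section{Proof of the main theorem} \label{theproof}

By proposition \ref{lower}, only \eqref{example} needs to be proved. Let $k := \lfloor n/2 \rfloor$, let $\mathcal S$ be the family of all $k$-element subsets of $\{1,\ldots,n\}$, and let $M := \# \mathcal S$. We will use the standard estimate
\begin{equation} \binom{m}{\lfloor m/2 \rfloor} \geq \frac{2^{m-1}}{\sqrt{m}}, \qquad m \geq 1, \label{binom} \end{equation}
which gives $3n^2/M \leq 6 n^{5/2} 2^{-n} = \theta$. If $M < n^2$, then $\theta > 1$ and $u = x_1 \cdots x_n$ satisfies \eqref{example}, since $|u| \leq \epsilon$ whenever $x_1 \leq \epsilon$. We may therefore assume that $M \geq n^2$, and we set
\[ q := \left\lfloor \frac{M}{n^2} \right\rfloor \geq \frac{M}{2n^2}, \qquad R := nq. \]

\subsection{Covering lemma}

For $\alpha \in J^n$ and $S \in \mathcal S$, write $\alpha(S) := \sum_{i \in S} \alpha_i$. We need to cover the simplex $|\alpha| < R$ by thin slabs, using just one slab for each of the linear forms $\alpha(S)$.

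\begin{lemma} \label{cover}
There are integers $s_S \in \{0,n,2n,\ldots,R-n\}$, one for each $S \in \mathcal S$, such that every $\alpha \in J^n$ with $|\alpha| < R$ satisfies
\begin{equation} s_S \leq \alpha(S) < s_S + n \label{slab} \end{equation}
for at least one $S \in \mathcal S$.
\end{lemma}
\begin{proof}
Choose the $s_S$ independently and uniformly from the $q$ allowed values. Fix $\alpha$ with $|\alpha| < R$. For each $S$ we have $0 \leq \alpha(S) < R$, so \eqref{slab} holds with probability exactly $1/q$. The probability that it fails for all $S$ is
\[ (1 - 1/q)^M \leq e^{-M/q} \leq e^{-n^2}. \]
Since $R \leq M \leq 2^n$, there are at most $R^n \leq 2^{n^2}$ multiindices to consider. The probability that at least one of them is not covered is therefore at most $(2/e)^{n^2} < 1$.
\end{proof}

\subsection{Construction of the phase and conclusion} \label{conclusion}

Fix the integers $s_S$ of lemma \ref{cover}; they do not depend on $A$. Using the digits of section \ref{digitsec}, define
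\[ B_S := A^{s_S} \sum_{\substack{\alpha \in J^S \\ s_S \leq |\alpha| < s_S + n}} \tau^{|\alpha|} \Phi_\alpha, \qquad G_S := A^{-s_S} \prod_{i \in S^c} g(x_i) \]
for $S \in \mathcal S$, together with the remainder
\[ r := \sum_{\substack{\alpha \in J^n \\ |\alpha| \geq R}} \tau^{|\alpha|} \Phi_\alpha. \]
By \eqref{size}, $|B_S| \lesssim 1$ and $|r| \lesssim A^{-R}$ on $Q$. Each $\alpha$ occurring in $B_S$ has $|\alpha| < s_S + n \leq R$, so \eqref{lattice} applies to it. As $\tau^{-1}$ is an integer, it follows that on $K^n$ every $B_S$ takes values in $L^{-1} \Z$, where
\[ L := \tau^{-R} A^{n+k}. \]
All members of $\mathcal S$ have the same cardinality, and $|K^n| \geq 2^{-n}$. Lemma \ref{oneeq} thus provides a degenerate function $h$ and a set $E \subseteq Q$ such that
\begin{equation} h + \sum_{S \in \mathcal S} B_S G_S = 0 \mbox{ on } E, \qquad |E| \gtrsim A^{-(n+k)}. \label{onE} \end{equation}
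Our phase is
\[ u := \tau^{-nR} \Big( h + \sum_{S \in \mathcal S} B_S G_S + r \Big). \]

We first compute its mixed derivative. By \eqref{gprod}, the product $B_S G_S$ is the sum of $\tau^{|\alpha|} \Phi_\alpha$ over exactly those $\alpha \in J^n$ which satisfy \eqref{slab}. Hence
\[ \sum_{S \in \mathcal S} B_S G_S + r = \sum_{\alpha \in J^n} N(\alpha) \tau^{|\alpha|} \Phi_\alpha, \]
where $N(\alpha)$ is the number of $S$ for which \eqref{slab} holds, increased by one if $|\alpha| \geq R$. Lemma \ref{cover} says that $N(\alpha) \geq 1$ for every $\alpha$, and clearly $N(\alpha) \leq M + 1 \leq 2^n$. Since $\partial_1 \cdots \partial_n h = 0$, lemma \ref{positive} gives
\[ 1 \leq \partial_1 \cdots \partial_n u \lesssim 1 \mbox{ on } Q. \]

Next, \eqref{onE} shows that $u = \tau^{-nR} r$ on $E$, so $|u| \leq C_0 A^{-R}$ there for some $C_0$ depending only on $n$. Given $\epsilon \in (0,1)$, take $A$ to be the least integer such that $A \geq 2$ and $C_0 A^{-R} \leq \epsilon$. Then $A \lesssim \epsilon^{-1/R}$, and
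\[ \left| \set{x \in Q}{|u(x)| \leq \epsilon} \right| \geq |E| \gtrsim \epsilon^{(n+k)/R}. \]
Finally,
\[ \frac{n+k}{R} \leq \frac{3}{2q} \leq \frac{3n^2}{M} \leq \theta. \]
This establishes \eqref{example} and completes the proof of theorem \ref{maintheorem}. \qed

\section{Applications and extensions} \label{therest}

\subsection{Low dimensions}

In few variables it pays to use sets of two different sizes in lemma \ref{oneeq}. This creates additional terms in \eqref{vanish}, but they can be arranged to have a favorable sign. The equation we use has the shape $\sum_{i<j} a_i a_j + \sum_i b_i = \mathrm{const}$. In two variables this is the familiar grid of points and lines which shows that the Szemer\'{e}di-Trotter theorem is sharp. The relationship between such incidence patterns and the absence of positive orthogonal cycles in a zero-one matrix goes back to Pach and Tardos \cite{pt}.

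\begin{proof}[Proof of theorem \ref{lowdim}]
Take $R = 3$, and let $\mathcal S$ consist of all subsets of $\{1,\ldots,n\}$ with one or two elements. Define
\begin{align*}
B_{\{i\}} & := A \left( \tau \phi_1(x_i) + \tau^2 \phi_2(x_i) \right), & G_{\{i\}} & := A^{-1} \prod_{l \neq i} g(x_l), \\
B_{\{i,j\}} & := \phi_0(x_i) \phi_0(x_j), & G_{\{i,j\}} & := \prod_{l \neq i,j} g(x_l).
\end{align*}
By \eqref{size} and \eqref{lattice}, each $B_S$ is $O(1)$ on $Q$ and takes values in $\tau^2 A^{-2} \Z$ on $K^n$. Lemma \ref{oneeq} gives a degenerate $h$ such that
\[ f := h + \sum_{S \in \mathcal S} B_S G_S + \sum_{i \neq j} B_{\{i,j\}} G_{\{i\}} \]
vanishes on a set $E$ with $|E| \gtrsim A^{-2}$. Let $r$ be the sum of $\tau^{|\alpha|} \Phi_\alpha$ over those $\alpha \in J^n$ which have at least $n-1$ entries equal to $3$, and let $u := \tau^{-3n}(f + r)$. By \eqref{size}, $|u| \lesssim A^{-3(n-1)}$ on $E$.

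As before, \eqref{gprod} gives $\sum_S B_S G_S + r = \sum_\alpha N(\alpha) \tau^{|\alpha|} \Phi_\alpha$. Now $N(\alpha)$ is the number of entries of $\alpha$ equal to $1$ or $2$, plus the number of unordered pairs of entries equal to $0$, plus one if at least $n-1$ entries equal $3$. If the first two contributions vanish, the third does not. Therefore
\[ 1 \leq N(\alpha) \leq n + \binom{n}{2} + 1 \leq 2^n, \]
and lemma \ref{positive} applies to this sum. Since $\phi_0 = \sigma_1$, the additional terms are
\[ B_{\{i,j\}} G_{\{i\}} = A^{-1} \, \sigma_1(x_i) \, (\sigma_1 g)(x_j) \prod_{l \neq i,j} g(x_l). \]
Summation by parts gives $g = \sum_{m=0}^{2} (\tau^m - \tau^{m+1}) \sigma_{m+1} + \tau^3 \sigma_4$. By \eqref{stairs}, then, each of $\sigma_1$, $g$, and $\sigma_1 g$ has a derivative on $[0,1]$ which is nonnegative and $O(1)$. The mixed derivative of every additional term is thus also nonnegative and $O(1)$, and we conclude that $1 \leq \partial_1 \cdots \partial_n u \lesssim 1$. Choosing $A$ in terms of $\epsilon$ as in section \ref{conclusion} gives \eqref{example} with $\theta = \frac{2}{3(n-1)}$.
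\end{proof}

\subsection{Phases with constant derivative}

For theorem \ref{exact} we can no longer rely on lemma \ref{positive}, and every significant product of digits must be counted exactly once. We replace the random covering by an explicit one, in which the set $S$ itself records which digits occur in $B_S$.

\begin{proof}[Proof of theorem \ref{exact}]
Let $p \geq 2$ be the largest integer with $p(p+1) \leq n$, and take
\[ R := \binom{p}{\lfloor p/2 \rfloor}. \]
Fix disjoint subsets $I_0, I_1, \ldots, I_p$ of $\{1,\ldots,n\}$, each with $p$ elements, where $I_0 = \{1,\ldots,p\}$. For each $i$, list the subsets of $I_i$ with $\lfloor p/2 \rfloor$ elements as $I_i(0), \ldots, I_i(R-1)$. Given $a = (a_1,\ldots,a_p) \in \{0,\ldots,R-1\}^p$ and $s \in \{0,\ldots,R-1\}$, let
\[ U(a) := I_1(a_1) \cup \cdots \cup I_p(a_p), \qquad S(a,s) := I_0(s) \cup U(a). \]
Distinct pairs $(a,s)$ give distinct sets $S(a,s)$, and all of these sets have cardinality $k := (p+1) \lfloor p/2 \rfloor$, where $1 \leq k \leq n/2$. Let $\mathcal S$ be the family they form. For $S = S(a,s)$, put $m := s + \sum_{i \in I_0(s)} a_i$ and define
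\begin{align*}
B_S & := A^{m} \prod_{i \in I_0(s)} \phi_{a_i}(x_i) \sum_{\substack{\alpha \in J^{U(a)} \\ |\alpha| = s}} \Phi_\alpha, \\
G_S & := A^{-m} \prod_{i \in I_0 \setminus I_0(s)} \phi_{a_i}(x_i) \prod_{i \notin I_0 \cup U(a)} x_i.
\end{align*}
Then $B_S$ depends only on $x_S$ and $G_S$ only on $x_{S^c}$. By \eqref{size} and \eqref{lattice}, $B_S$ is $O(1)$ on $Q$ and takes values in $A^{-k} \Z$ on $K^n$.

Fix $a$. The sum of $\Phi_\alpha$ over all $\alpha \in J^{U(a)}$ equals $\prod_{i \in U(a)} x_i$, and the terms with $|\alpha| \geq R$ contribute $O(A^{-R})$. Consequently
\[ \sum_{s=0}^{R-1} B_{S(a,s)} G_{S(a,s)} = \prod_{i=1}^p \phi_{a_i}(x_i) \prod_{i=p+1}^n x_i + O(A^{-R}). \]
Now sum over $a$. Since $\sum_{j<R} \phi_j(t) = t + O(A^{-R})$, we obtain
\begin{equation} \sum_{S \in \mathcal S} B_S G_S = x_1 \cdots x_n + O(A^{-R}) \mbox{ on } Q. \label{exactsum} \end{equation}

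Replace each $x_i$ by $x_i^{\beta_i}$, and call the resulting functions $\tilde B_S$ and $\tilde G_S$. The map $t \mapsto t^{\beta_i}$ carries $[0,1]$ onto itself with Lipschitz constant $\beta_i$, so the preimage of $K$ has measure at least $1/(2 \beta_i)$. Hence all the $\tilde B_S$ take values in $A^{-k} \Z$ on a set of measure $\gtrsim 1$. By lemma \ref{oneeq}, there is a degenerate $h$ such that $h + \sum_S \tilde B_S \tilde G_S$ vanishes on a set of measure $\gtrsim A^{-k}$. On this set $|x^\beta + h| \lesssim A^{-R}$, by \eqref{exactsum}. Choosing $A$ as in section \ref{conclusion} gives
\[ \left| \set{x \in Q}{|x^\beta + h(x)| \leq \epsilon} \right| \gtrsim \epsilon^{k/R}. \]
The definition of $p$ implies that $\sqrt{n} - \frac32 < p < \sqrt{n}$, so by \eqref{binom},
\[ \frac{k}{R} \leq n \sqrt{p} \, 2^{-p} \leq 3 n^{5/4} 2^{-\sqrt n}. \]
For the last assertion of the theorem, take $u := (x^\beta + h)/\beta!$.
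\end{proof}

\subsection{Oscillatory integrals}

\begin{proof}[Proof of corollary \ref{osccor}]
We use the standard passage from decay estimates to sublevel sets. Suppose that a phase $u$ satisfies \eqref{osc} for all $\lambda \neq 0$, where $0 < \gamma < 1$. Writing a Gaussian in terms of its Fourier transform, we have
\begin{align*}
\left| \set{x \in Q}{|u(x)| \leq \epsilon} \right| & \leq e^{1/2} \int_Q e^{-u^2/(2\epsilon^2)} dx \\
& = \frac{e^{1/2}}{\sqrt{2\pi}} \int_\R e^{-t^2/2} \int_Q e^{i t u/\epsilon} dx \, dt \\
& \leq C \epsilon^\gamma \int_\R e^{-t^2/2} |t|^{-\gamma} dt.
\end{align*}
Thus $u$ satisfies \eqref{sub} with $\delta = \gamma$, and with a constant depending only on $C$ and $\gamma$. When $|\beta| \geq 2$ we know that $\delta_\beta < 1$, and it follows that $\gamma_\beta \leq \delta_\beta$.

For $\beta = (2,1,\ldots,1)$, inequality \eqref{monotone} and theorem \ref{maintheorem} now give
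\[ \gamma_\beta \leq \delta_\beta \leq \delta_{n-1} \leq 12 n^{5/2} 2^{-n}, \]
while the lower bound is contained in proposition \ref{lower}. The second assertion follows from $\gamma_\beta \leq \delta_\beta$ and theorem \ref{exact}. For the third, write any degenerate function as $h = h_1 + \cdots + h_n$ with $h_j$ independent of $x_j$. Taking $F_j := e^{i \lambda h_j}$ in \eqref{multi} shows that the phases $x_1 \cdots x_n + h$ satisfy \eqref{osc} uniformly in $h$. They therefore satisfy \eqref{sub} uniformly with $\delta = \gamma$, and theorem \ref{exact} gives the stated bound on $\gamma$.
\end{proof}

We close by recording what has not been settled. The bounds of theorem \ref{maintheorem} differ by a factor of order $n^{5/2}$. In three variables, theorem \ref{lowdim} only reproduces the exponent $\frac13$, so the range $\frac14 \leq \delta_3 \leq \frac13$ is unchanged. Lastly, when every entry of $\beta$ is at least two, or when $\partial^\beta u$ is required to be constant, theorem \ref{exact} shows that the exponent decays faster than any power of $n$, but we do not know whether it decays exponentially.

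\end{document}
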